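\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,natbib}
\newcommand{\bz}{{\bf z}}
\newcommand{\bff}{{\bf f}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\indep}{\perp\!\!\!\perp}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{condition}{Condition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}[section]

\title{\bf Graphical Models with Convex Potentials Can Be Learned Efficiently from Logarithmically Many Observations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Existing guarantees for recovering a high-dimensional conditional independence graph from continuous data rest on a parametric form or on smoothness, and usually on eigenvalue conditions too. We show that convexity can replace all of these. If a density on $\R^d$ has arbitrary convex pair potentials and every edge has strength at least $\kappa$ in total variation, then its graph can be recovered from $\mathrm{poly}(1/\kappa)\log d$ observations in time nearly quadratic in $d$. The potentials may be non-smooth or infinite, the covariance matrix may be arbitrarily ill conditioned, and no bound on the degree is assumed. The method extends to interactions of any order. For all log-concave laws of degree $s$ and $\kappa\le c/s$, the minimax sample size is of order $s\kappa^{-2}\log(d/s)$ plus a term free of $d$. That term is $\kappa^{-\Theta(s)}$ for small $\kappa$.
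\end{abstract}

\section{Introduction}

When many variables are recorded on few subjects, a basic summary of the data is the conditional independence graph. For a random vector $\bz=(z^{(1)},\dots,z^{(d)})$, this graph omits the edge $\{i,j\}$ exactly when
\begin{equation}\label{eq:null}
H_{0,ij}:\quad z^{(i)}\indep z^{(j)}\mid \bz^{(-i,-j)}
\end{equation}
holds. For Gaussian data, a sparse graph can be recovered from a number of observations that is logarithmic in $d$ \citep{MB06}. This paper asks how much of that survives when the form of the density is unknown.

Deciding \eqref{eq:null} for a single pair is already delicate. \cite{SP20} proved that a test valid for all continuous distributions has no power beyond its level. \cite{NBW21} obtained minimax tests under smoothness, for a low-dimensional conditioning variable. \cite{FFX20} handle many conditioning variables by regressing them out and applying distance covariance to the residuals. This tests \eqref{eq:null} when the regression errors are independent of the regressors. Such independence is automatic for Gaussian vectors, but it fails in very simple non-Gaussian models (Example \ref{ex:order}).

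We work instead under a shape constraint. Suppose that $\bz$ has density
\begin{equation}\label{eq:model}
p(\bz)\propto\exp\Big\{-\sum_{S\in\mathcal S}V_S(\bz^{(S)})\Big\},
\end{equation}
where $\mathcal S$ is an unknown family of sets of nodes and each potential $V_S$ is an unknown convex function with values in $(-\infty,\infty]$. \cite{KKRSS22} proposed this model as a nonparametric version of the Gaussian graphical model, and studied maximum likelihood for a given graph. Our aim is to find the graph.

There are two obstacles. The potentials may have kinks and infinite walls, so the log-density need have no useful derivatives. Also, the conditional spread of a variable may be arbitrarily small compared with its marginal spread, and an edge may be visible only at the smaller scale. For the first obstacle, we displace one coordinate of each observation at random and train a sparse additive classifier to tell the original from the displaced copy. For the second, we prove that convexity reveals the right size of displacement. With pair potentials, the best linear regression on a \emph{single} other variable already attains the true conditional spread, up to a factor polynomial in the degree. At that scale the log-odds of the classifier can be approximated by bounded step functions.

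Two lines of earlier work are closest to ours.

The first concerns Gaussian models without eigenvalue conditions. \cite{MVL20} showed that $O(s\kappa^{-2}\log d)$ observations suffice for degree $s$ and partial correlations at least $\kappa$, using an exhaustive search. \cite{KKMM20} gave polynomial-time algorithms for the walk-summable models of \cite{MJW06}, which have convex quadratic pair potentials. They showed that one greedy regression step controls the conditional variance, and they bounded the degree of attractive models by $\kappa^{-2}$. Our Lemma \ref{lem:scale} and Theorem \ref{thm:degree} are nonparametric counterparts of these two facts. Their proofs use the precision matrix and electrical networks, which are not available here.

The second concerns non-Gaussian Markov random fields. Discrete models with bounded interactions can be learned efficiently \citep{B15,KM17,WSD19}, at a cost that must be exponential in the size of the interactions \citep{SW12}. For continuous data, high-dimensional results assume a Gaussian copula \citep{LLW09}, a known finite basis on a bounded domain \citep{SSW21}, or smooth potentials with incoherence-type conditions \citep{SKX15,J15}. \cite{SJMVL26} treat polynomial potentials with sample size polynomial in $d$. Methods for general densities work through the Hessian of the log-density or of a smoothed version \citep{BMMZ21,KKCW26}.

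We make two contributions. First, we give a computationally efficient test of \eqref{eq:null}, with finite-sample error control over all pairs, under model \eqref{eq:model}. For pair potentials it recovers the graph from $\mathrm{poly}(1/\kappa)\log d$ observations, and the edge strength $\kappa$ is the only parameter of the distribution that enters. To our knowledge, no such guarantee was known for a nonparametric family of potentials. Second, we bound the minimax sample size over all log-concave laws from both sides. For large $d$ it has exactly the order of the Gaussian bound of \cite{MVL20}.

Section \ref{sec:methods} describes the procedures and Section \ref{sec:theory} states the results. Section \ref{sec:examples} gives examples, and Section \ref{sec:disc} discusses limitations. The proofs are in the Appendix.

\section{Methods}\label{sec:methods}
\subsection{Edge strength and a brief review of log-concavity}

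We write $\|\cdot\|$ for the Euclidean norm, $\TV$ for total variation distance and $\preceq$ for the semidefinite order. The letters $C$ and $c$ denote positive absolute constants that may change from line to line. The constant $C_0$ is a fixed, sufficiently large integer.

\begin{definition}(Edge strength) The strength $\kappa_{ij}$ of the pair $\{i,j\}$ is the expected total variation distance between the conditional law of $(z^{(i)},z^{(j)})$ given $\bz^{(-i,-j)}$ and the product of its marginals. Equivalently, in terms of conditional densities of $z^{(i)}$,
\[
\kappa_{ij}=\E\,\TV\{p(\cdot\mid\bz^{(-i)}),\,p(\cdot\mid\bz^{(-i,-j)})\}.
\]
\end{definition}

Thus $\kappa_{ij}=0$ exactly when \eqref{eq:null} holds. For a Gaussian vector, $\kappa_{ij}$ is within constant factors of the absolute partial correlation.

A function is log-concave if it equals $e^{-V}$ with $V$ convex. Integrating out some of its arguments preserves this property \citep{P73}. A random vector is isotropic if it has mean zero and identity covariance. If $Y\in\R^k$ is isotropic with log-concave density $g$, then
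\begin{equation}\label{eq:LV}
g(v)\ge e^{-Ck}\sup g\quad\text{for }\|v\|\le 1/9,\qquad \E\langle u,Y\rangle^4\le C\|u\|^4\quad\text{for all }u.
\end{equation}
See Section 5 of \cite{LV07}, in particular Theorem 5.14.

\subsection{Conditional independence test via random displacement}\label{sec:test}

Fix a node $i$. Write $x=z^{(i)}$ and $\bff=\bz^{(-i)}$, with subvectors $\bff_A$ and $\bff_{-j}$. The test takes three inputs: a bound $r\ge2$ on the number of variables in a potential, a bound $m\ge1$ on the number of potentials at a node, and a target strength $\kappa\in(0,1]$. Set
\[
Q=\lceil C_0mr/\kappa\rceil,\qquad \epsilon=Q^{-22},\qquad \Lambda=Q^{11}.
\]
Let $\mathfrak A$ be the family of all sets of at most $r-1$ nodes other than $i$. The $n$ i.i.d.\ observations are split into two halves.

\medskip
\noindent{\bf Step 1:} Cut the first half into blocks of size $C_0r^2$. For $A\in\mathfrak A$, compute the empirical second moment matrix of $(1,x,\bff_A)$ in every block. Select a block whose matrix $M$ satisfies $M'/4\preceq M\preceq4M'$ for the matrices $M'$ of more than half of the blocks. Let $W_A$ be an affine map that gives $(x,\bff_A)$ mean zero and identity covariance in the selected block. Let $\hat\ell_A$ be the root mean squared residual, in that block, of the least squares fit of $x$ on $(1,\bff_A)$.

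\medskip
\noindent{\bf Step 2:} Put $\hat\ell=\min_{A\in\mathfrak A}\hat\ell_A$, $\hat\ell_{-j}=\min_{A\in\mathfrak A,\,j\notin A}\hat\ell_A$ and $\tau=Q^5\hat\ell$.

\medskip
\noindent{\bf Step 3:} Divide the box $[-1/\epsilon,1/\epsilon]^{|A|+1}$ into cubic cells of side $\epsilon^2$. Let $\mathcal G$ consist of the functions
\[
g(x,\bff)=ax/\tau+\sum_{A\in\mathfrak A}g_A\{W_A(x,\bff_A)\},\qquad |a|+\sum_A\|g_A\|_\infty\le\Lambda,
\]
where $g_A$ is constant on cells and zero outside the box. Let $\mathcal G_{-j}$ be the subclass in which $g_A=0$ whenever $j\in A$.

\medskip
\noindent{\bf Step 4:} Give each observation of the second half an independent $t$, uniform on $[-\tau,\tau]$. Let $\hat L$ be the empirical version, on that half, of
\[
L(g)=\E\log\big[1+\exp\{g(x,\bff)-g(x+t,\bff)\}\big].
\]
Find $\hat g$ and $\hat g_{-j}$ that minimize $\hat L$ to within $\epsilon$ over $\mathcal G$ and $\mathcal G_{-j}$. Define $T_j=\hat L(\hat g_{-j})-\hat L(\hat g)$.

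\medskip
\noindent{\bf Step 5:} Reject $H_{0,ij}$ if $\hat\ell_{-j}>Q^4\hat\ell$ or $T_j>5\epsilon$.
\medskip

The loss in Step 4 is the conditional noise-contrastive loss of \cite{CG18}. It is convex in $g$ and involves no normalizing constant. Refitting without one variable is the leave-one-covariate-out idea of \cite{LGRTW18}. The selection in Step 1 is the usual generalization of the median of means \citep{HS16}.

\subsection{Building the graph}\label{sec:graph}

Run the test at every node, and let $\hat E$ contain $\{i,j\}$ if $H_{0,ij}$ is rejected at either endpoint. In Step 4 we compute $\hat g$ and $\hat g_{-j}$ by $8\Lambda^2/\epsilon$ Frank--Wolfe iterations started at zero. If $\hat g$ already belongs to $\mathcal G_{-j}$, we take $\hat g_{-j}=\hat g$, so that only a few refits are needed.

\subsection{Extension to all log-concave laws}\label{sec:exh}

When only a bound $s$ on the degree is known and computation is no concern, the following rule needs fewer observations. It adapts the support testing step of \cite{MVL20}. Put $Q_1=\lceil C_0s/\kappa\rceil$. Standardize each set of at most $2s+1$ variables as in Step 1, with $r=2s+1$. Estimate its law from the second half by a histogram on the box with sides $[-Q_1,Q_1]$, using cells of side $Q_1^{-2}$. Points outside the box are assigned to a fixed cell.

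For disjoint sets $S,S'$ of size at most $s$ that do not contain $i$, define
\[
\kappa(i,S'\mid S)=\TV\big(P_{i,S,S'},\;P_{i\mid S}\,P_{S,S'}\big),
\]
where subscripts indicate marginal and conditional laws. Let $\hat\kappa(i,S'\mid S)$ be the same functional of the histogram for $\{i\}\cup S\cup S'$. Estimate the neighborhood of $i$ by a smallest $S$ such that $\hat\kappa(i,S'\mid S)<\kappa/4$ for every $S'$.

\section{Theoretical Results}\label{sec:theory}

Let $G$ be a graph with edge set $E$, and let $N_i$ be the set of neighbors of $i$. The analysis needs one condition.

\begin{condition}\label{cond}
The vector $\bz$ has a log-concave density. For every $i$, with $x=z^{(i)}$, $\bff=\bz^{(-i)}$ and $N=N_i$, the law of $x$ given $\bff$ depends only on $\bff_N$. Moreover $(x,\bff_N)$ has density
\[
\exp\Big\{-\sum_{A\in\mathcal A}U_A(x,\bff_A)-U_0(\bff_N)\Big\}.
\]
Here $U_A$ and $U_0$ are convex with values in $(-\infty,\infty]$, and $\mathcal A$ is a family of at most $m$ sets, each of size at most $r-1$, whose union is $N$.
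\end{condition}

\begin{remark}\label{rem}
Condition \ref{cond} covers two main cases.
\begin{enumerate}
\item In model \eqref{eq:model}, let $G$ join the nodes that share a set of $\mathcal S$. If each set has at most $r$ nodes and each node lies in at most $m$ sets, the condition holds. The function $U_0$ comes from integrating the factors that do not involve $x$, and it is convex by Pr\'ekopa's theorem.
\item Every log-concave law whose graph $\{\{i,j\}:\kappa_{ij}>0\}$ has degree at most $s$ satisfies the condition with $m=1$ and $r=s+1$, by Lemma \ref{lem:markov}.
\end{enumerate}
\end{remark}

\begin{theorem}\label{thm:main}
Suppose that Condition \ref{cond} holds, $0<\delta\le1/2$, and
\[
n\ge Q^{C}\log(d/\delta)+Q^{Cr},\qquad Q=\lceil C_0mr/\kappa\rceil .
\]
Then with probability at least $1-\delta$,
\[
\{\{i,j\}:\kappa_{ij}\ge\kappa\}\subset\hat E\subset E .
\]
The set $\hat E$ is computed with at most $d^{\,r}n^{C}$ operations in real arithmetic.
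\end{theorem}

Theorem \ref{thm:main} controls the familywise error even when some edges are weak. The coefficient of $\log d$ is polynomial in all the parameters. The nonparametric cost $Q^{Cr}$ is additive and depends exponentially only on the order $r$ of the interactions.

For pair potentials the parameter $m$ can be removed, because convexity limits the number of strong edges at a node.

\begin{theorem}\label{thm:degree}
In model \eqref{eq:model} with $|S|\le2$ for all $S\in\mathcal S$, every node $i$ satisfies $|\{j:\kappa_{ij}\ge\kappa\}|\le C\kappa^{-9}$ for all $\kappa\in(0,1]$.
\end{theorem}

\begin{corollary}\label{cor:pair}
Let $p(\bz)\propto\exp\{-\sum_iV_i(z^{(i)})-\sum_{\{i,j\}\in E}V_{ij}(z^{(i)},z^{(j)})\}$ with arbitrary convex potentials, and suppose that $\kappa_{ij}\ge\kappa$ on $E$. If $n\ge(2/\kappa)^C\log(d/\delta)$, then a procedure that knows only $\kappa$ returns $E$ with probability at least $1-\delta$, using $d^2n^C$ operations.
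\end{corollary}

Order $\kappa^{-2}\log d$ observations are needed even for a Gaussian model with one edge \citep{WWR10}. So the sample size in Corollary \ref{cor:pair} is optimal apart from the exponent of $\kappa$.

Finally, let $\mathcal P(d,s,\kappa)$ be the class of log-concave laws on $\R^d$ whose graph has degree at most $s$ and whose nonzero strengths are at least $\kappa$. Let $n^*$ be the least sample size at which some estimator recovers the graph with probability at least $3/4$ throughout this class.

\begin{theorem}\label{thm:minimax}
For $s\ge2$, $d\ge4(s+1)$ and $0<\kappa\le c/s$,
\[
c\,\frac{s\log(d/s)}{\kappa^2}+c\Big(\frac{c}{s^6\kappa}\Big)^{(s-1)/8}
\le n^*\le
C\,\frac{s\log(d/s)}{\kappa^2}+\Big(\frac{Cs}{\kappa}\Big)^{Cs}.
\]
The rule of Section \ref{sec:exh} attains the upper bound.
\end{theorem}

For large $d$, Theorem \ref{thm:minimax} gives $n^*\asymp s\kappa^{-2}\log d$. For $\kappa\le cs^{-12}$, the second term on each side is $\kappa^{-\Theta(s)}$. By Remark \ref{rem}, the exponent $Cr$ in Theorem \ref{thm:main} therefore has the right order.

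\section{Examples}\label{sec:examples}

\begin{example}\label{ex:order}[Order constraints]
Let $\bz$ be uniform on $\{0\le z^{(1)}\le\dots\le z^{(d)}\le1\}$, and put $z^{(0)}=0$ and $z^{(d+1)}=1$.
\end{example}

The potentials take only the values $0$ and $\infty$, and the graph is a path. An adjacent pair is conditionally uniform on a triangle, so its strength is an absolute constant. Corollary \ref{cor:pair} recovers the path from $O(\log d)$ observations. Yet the covariance matrix has condition number of order $d^2$, and all derivatives of $\log p$ vanish inside the support.

Residual independence gives the wrong graph here. For non-adjacent $i,j$, the regressions on $\bz^{(-i,-j)}$ are affine, with errors $D_iu_i$ and $D_ju_j$. In this expression $D_i=z^{(i+1)}-z^{(i-1)}$, and $u_i,u_j$ are uniform on $[-1/2,1/2]$, independent of each other and of $(D_i,D_j)$. Sums of disjoint spacings are negatively correlated, and hence so are the absolute errors. The errors are therefore dependent for every non-adjacent pair.

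\begin{example}[Linear structural equations]
Let $z^{(j)}=\sum_{k\in\mathrm{pa}(j)}\beta_{jk}z^{(k)}+\varepsilon_j$ on an acyclic directed graph, with independent log-concave errors of unknown laws.
\end{example}

This is model \eqref{eq:model} with one potential per equation, and $G$ is the moral graph. Theorem \ref{thm:main} applies with $r-1$ and $m-1$ bounding the in-degree and the out-degree. The coefficients and the error variances are unrestricted.

\section{Discussion}\label{sec:disc}

Convexity of the potentials makes conditional independence testable given exponentially many variables, and makes the graph efficiently learnable. The results are theoretical. We have not optimized the exponents in Theorems \ref{thm:main} and \ref{thm:degree}, and the tuning in Section \ref{sec:test} is far too conservative for direct use. We do not know whether an efficient method can attain the dependence $\kappa^{-2}$ for convex pair potentials. The constant in the exponent $\Theta(s)$ of Theorem \ref{thm:minimax} is also undetermined. Finally, the running time $d^r$ requires each potential to be convex. If only their sum is convex, our bound is $d^{s+1}$.

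\section*{Appendix}

\begin{lemma}\label{lem:geom}
Let $Y\in\R^k$ be isotropic with log-concave density $g=e^{-V}$, and let $K\subset\R^k$ be convex.
\begin{enumerate}
\item[(a)] Subgradients of $V$ at $0$ have norm at most $Ck$, and $\E\{V(Y)-V(0)\}^4\le Ck^4$.
\item[(b)] For a unit vector $u$, $\int_{u^\perp}\sup_tg(y+tu)\,dy\le Ck$.
\item[(c)] For any $u$, both $\PP(Y\in K,\,Y+u\notin K)$ and $\|g(\cdot+u)-g\|_1$ are at most $Ck\|u\|$.
\item[(d)] $\PP\{\mathrm{dist}(Y,\partial K)\le\rho\}\le Ck^3\rho$.
\end{enumerate}
Parts (c) and (d) hold for every log-concave $Y$ with $\Cov(Y)\succeq I/8$.
\end{lemma}

\begin{proof}
These facts are standard, and we derive them from \eqref{eq:LV}.

(a) A subgradient $w$ satisfies $\langle w,v\rangle\le V(v)-V(0)\le Ck$ for $\|v\|\le1/9$. Also $V-V(0)\ge-Ck$, and convexity gives $\E e^{\{V(Y)-V(0)\}/2}\le\int e^{-V(y/2)}dy=2^k$.

(b) Put $\lambda=k/(k+1)$. For $\xi=y+tu$ and $|t'|\le1/9$, log-concavity and \eqref{eq:LV} give $g\{\lambda\xi+(1-\lambda)t'u\}\ge e^{-C}g(\xi)$. So the marginal density on $u^\perp$ at $\lambda y$ is at least $(c/k)\sup_tg(y+tu)$. Integrate over $y$ and use $\lambda^{-(k-1)}\le e$.

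(c) On a line parallel to $u$, the set $\{y\in K:y+u\notin K\}$ has length at most $\|u\|$. By unimodality, the variation of $g$ along the line is twice its supremum there. Both bounds now follow from (b).

(d) Let $K_\rho$ be the closed $\rho$-neighborhood of $K$. A point $y$ within $\rho$ of $\partial K$ lies in $K_\rho$, while a supporting hyperplane shows that the ball of radius $3\rho$ about $y$ is not contained in $K_\rho$. That ball lies in the convex hull of the $2k$ points $y\pm3\rho\sqrt k\,e_l$, so one of these points is outside $K_\rho$. Apply (c) to each of them.

For the last claim, the map to isotropic position stretches distances by at most $\sqrt8$.
\end{proof}

Let $\ell_A^2$ be the population mean squared residual of the least squares fit of $x$ on $(1,\bff_A)$. It is the reciprocal of the $(x,x)$ entry of the inverse covariance matrix of $(x,\bff_A)$. Hence adding $t$ to $x$ moves $(x,\bff_A)$ by $|t|/\ell_A$ in isotropic coordinates. In the same way it moves $W_A(x,\bff_A)$ by $|t|/\hat\ell_A$.

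\begin{lemma}\label{lem:white}
If $\bz$ is log-concave and Step 1 uses at least $C\log(1/\eta)$ blocks, then for each $A$, with probability at least $1-\eta$, the vector $Y=W_A(x,\bff_A)$ for a fresh observation satisfies
\begin{equation}\label{eq:white}
\E YY^{\top}\preceq8I,\qquad\Cov(Y)\succeq I/8,\qquad\text{and}\qquad 1/3\le\hat\ell_A/\ell_A\le3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $M_0$ be the population second moment matrix of $(1,x,\bff_A)$. In isotropic coordinates $M_0=I$, and by \eqref{eq:LV} a block matrix $M$ has $\E\|M-I\|_F^2\le C/C_0$. So $M_0/2\preceq M\preceq2M_0$ with probability at least $0.9$. Call such a block good. By Hoeffding's inequality, more than half of the blocks are good with probability at least $1-\eta$. Then every good block is eligible for selection, and any eligible block is within a factor $4$ of a good one. The selected matrix is thus within a factor $8$ of $M_0$. Variances and mean squared residuals are minima of the corresponding quadratic forms over affine sets, which gives \eqref{eq:white}.
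\end{proof}

The next lemma is the structural core of the paper. Fix a node, and put $\sigma=\ell_N$ and $D=|N|+1\le mr$.

\begin{lemma}\label{lem:scale}
Under Condition \ref{cond}, $p(x\mid\bff)\propto\exp\{-\beta x-b(x,\bff)\}$, where $b=\sum_{A\in\mathcal A}b_A(x,\bff_A)$ and each $b_A$ is convex and nonnegative. Moreover:
\begin{enumerate}
\item[(a)] $|\beta|\le CD/\sigma$ and $\E b^4\le CD^4$;
\item[(b)] $\E\sup_xp(x\mid\bff)\le CD/\sigma$, and $\ell_A\ge\sigma/(CD)$ for every set $A$;
\item[(c)] $\min_{A\in\mathcal A}\ell_A\le Cm^2rD\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the density of $(x,\bff_N)$ as $p=e^{-V}$. Its mean $\mu$ is interior to the support, so each $U_A$ and $U_0$ has a supporting affine function at $\mu$. Subtracting these defines $b_A\ge0$ and $b_0\ge0$, and
\[
V=V(\mu)+\langle w,\cdot-\mu\rangle+b+b_0 .
\]
In particular $w$ is a subgradient of $V$ at $\mu$. Let $\beta$ be its $x$-coordinate.

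(a) Pass to isotropic coordinates, where a unit step in $x$ has length $1/\sigma$. The bound on $\beta$ follows from Lemma \ref{lem:geom}(a). Since $0\le b\le V-V(\mu)-\langle w,\cdot-\mu\rangle$, the same lemma and \eqref{eq:LV} bound $\E b^4$.

(b) We have $\E\sup_xp(x\mid\bff)=\int\sup_xp(x,\bff_N)\,d\bff_N$. This is at most $CD/\sigma$ by Lemma \ref{lem:geom}(b) and the same change of variables. A density bounded by $H$ has variance at least $1/(12H^2)$. Jensen's inequality now gives $\ell_A^2\ge\E\Var(x\mid\bff)\ge\sigma^2/(CD)^2$.

(c) Let $\ell=\min_{A\in\mathcal A}\ell_A$. Choose $B=CD\ge1$ so that $\PP(b>B)\le1/4$. Choose $t_0$ with $|t_0|=c\ell/(mr)$ and $\beta t_0\le0$. For $A\in\mathcal A$, apply Lemma \ref{lem:geom}(c) to the marginal law of $(x,\bff_A)$ and the convex set $\{b_A\le B\}$:
\[
\PP\{b_A(x,\bff_A)\le B<b_A(x+t_0,\bff_A)\}\le Cr|t_0|/\ell_A\le1/(4m).
\]
So $b(x+t_0,\bff)\le mB$ with probability at least $1/2$. Put $t=t_0/(mB)$. On this event, convexity and $b\ge0$ give $b(x+t,\bff)\le b(x,\bff)+1$. Since $\beta t\le0$, it follows that $p(x+t,\bff_N)\ge p(x,\bff_N)/e$ there. Therefore
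\[
\int\min\{p(x,\bff_N),\,p(x+t,\bff_N)\}\,dx\,d\bff_N\ge1/(2e).
\]
On the other hand, the least squares residuals at $(x,\bff_N)$ and $(x+t,\bff_N)$ differ by $t$, so one of them is at least $|t|/2$ in absolute value. By Chebyshev's inequality the integral is at most $8\sigma^2/t^2$. Hence $|t|\le7\sigma$, which is (c).
\end{proof}

In the next two propositions we condition on the first half of the sample and assume \eqref{eq:white} for all $A\in\mathfrak A$. For large $C_0$, Lemma \ref{lem:scale} gives
\begin{equation}\label{eq:book}
\begin{gathered}
\sigma/Q\le\hat\ell\le\min_{A\in\mathcal A}\hat\ell_A\le Q^3\sigma,\qquad\tau\le Q^8\sigma,\\
|\beta|\tau\le Q^9,\qquad\E b^4\le Q^4,\qquad\E\sup_xp(x\mid\bff)\le Q/\sigma .
\end{gathered}
\end{equation}
Let $L^*=\E\log\{1+p(x+t\mid\bff)/p(x\mid\bff)\}$, the risk of the true potential.

\begin{proposition}\label{prop:signal}
Every $g$ has $L(g)\ge L^*$. If $\kappa_{ij}\ge\kappa$ and $\hat\ell_{-j}\le Q^4\hat\ell$, then $L(g)\ge L^*+10\epsilon$ for every $g\in\mathcal G_{-j}$.
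\end{proposition}

\begin{proof}
Abbreviate $p(x)=p(x\mid\bff)$ and $q(x)=p(x\mid\bff_{-j})$. For a nonnegative function $w$, put $\pi_w=w(x)/\{w(x)+w(x')\}$. Define the probability measure
\[
d\nu=(4\tau)^{-1}1\{|x-x'|\le\tau\}\,\{p(x)+p(x')\}\,dx\,dx'\,dP(\bff).
\]
Symmetrizing in $x$ and $x'=x+t$ shows that
\[
L(-\log w)-L^*=\int\mathrm{KL}(\pi_p,\pi_w)\,d\nu,
\]
where KL is the divergence between Bernoulli laws. This proves the first claim. The same identity for $(x,\bff_{-j})$ gives $L(g)\ge L(-\log q)$ on $\mathcal G_{-j}$. By the Pinsker and Jensen inequalities, $L(-\log q)-L^*\ge2\Delta^2$, where $\Delta=\int|\pi_p-\pi_q|\,d\nu$.

To bound $\Delta$ from below, note that
\begin{equation}\label{eq:cross}
2\kappa\le\E\int|p(x)-q(x)|\,dx\le\E\iint|p(x)q(x')-p(x')q(x)|\,dx\,dx' .
\end{equation}
We split the last integral into three parts. Since $\E\Var(x\mid\bff_{-j})\le9\hat\ell_{-j}^2\le9\tau^2/Q^2$, Chebyshev's inequality bounds the part with $|x-x'|>\tau$ by $36/Q^2\le\kappa/2$. Next, $\E\sup q\le\E\sup p\le Q/\sigma$. So the event $\sup q>4Q/(\kappa\sigma)$ has probability at most $\kappa/4$, and it contributes at most $\kappa/2$. On the remaining part we use
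\[
|p(x)q(x')-p(x')q(x)|=|\pi_p-\pi_q|\,\{p(x)+p(x')\}\{q(x)+q(x')\},
\]
which bounds its contribution by $32Q\tau\Delta/(\kappa\sigma)\le32Q^9\Delta/\kappa$. Thus \eqref{eq:cross} gives $\Delta\ge\kappa^2/(32Q^9)$. Since $\kappa Q\ge C_0$, we get $2\Delta^2\ge10Q^{-22}$.
\end{proof}

\begin{proposition}\label{prop:approx}
Some $g^\circ\in\mathcal G$, using only the sets $A\in\mathcal A$, has $L(g^\circ)\le L^*+\epsilon$.
\end{proposition}

\begin{proof}
We first truncate. Let $B=Q^{10}$, $c_A=\min(b_A,B)$ and $g_1=\beta x+\sum_{A\in\mathcal A}c_A$. Truncation at the observed point can only lower the loss. So if every $b_A$ is at most $B$ at the displaced point, the loss of $g_1$ is at most that of the true potential. Otherwise
\[
g_1(x,\bff)-g_1(x+t,\bff)\le b(x,\bff)+Q^9-B,
\]
and the loss is at most $e^{-B/4}+b\,1\{b>B/2\}$. Hence
\[
L(g_1)\le L^*+e^{-B/4}+8Q^4/B^3\le L^*+\epsilon/2 .
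\]

We next discretize. Regard $c_A$ as a function of $W_A(x,\bff_A)$, and let $g_A$ take on each cell the value of $c_A$ at its center. Let $Y$ be either $W_A(x,\bff_A)$ or $W_A(x+t,\bff_A)$. The displacement has length at most $\tau/\hat\ell_A\le Q^5$, so $\E\|Y\|^2\le4Q^{10}$. Thus $Y$ falls outside the box with probability at most $4Q^{10}\epsilon^2$.

For $0\le v<B$ the set $K_v=\{c_A\le v\}$ is convex. If it contains exactly one of a point $y$ and the center of its cell, then $y$ is within $\epsilon^2\sqrt r$ of $\partial K_v$. Given $t$, the vector $Y$ is log-concave with covariance at least $I/8$. Integrating Lemma \ref{lem:geom}(d) over $v$ gives
\[
\E|c_A(Y)-g_A(Y)|\le B\epsilon^2(Cr^4+4Q^{10})\le5Q^{20}\epsilon^2 .
\]
Put $g^\circ=\beta x+\sum_{A\in\mathcal A}g_A\circ W_A$. The function $\log(1+e^u)$ is $1$-Lipschitz, so $L(g^\circ)-L(g_1)\le10mQ^{20}\epsilon^2\le\epsilon/2$. Finally $|\beta|\tau+mB\le\Lambda$, so $g^\circ\in\mathcal G$.
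\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There are at most $d^r$ pairs $(i,A)$. By Lemma \ref{lem:white}, \eqref{eq:white} holds for all of them with probability at least $1-\delta/2$. Condition on such a first half, and fix a node.

Let $n'$ be the size of the second half, and let $J=(2/\epsilon^3)^r$ bound the number of cells. For observation $k$, let $v_{A,k}$ be the difference between the cell indicator vectors of the observed and the displaced point. Treat the linear term as one more block, with $v_k=-t_k/\tau$. With independent random signs $e_k$, symmetrization and contraction give
\[
\E\sup_{\mathcal G}|\hat L-L|\le4\Lambda\,\E\max_A\Big\|\frac1{n'}\sum_ke_kv_{A,k}\Big\|_1 .
\]
Each norm has mean at most $(2J/n')^{1/2}$ and changes by at most $4/n'$ when one observation is changed. The supremum itself changes by at most $4\Lambda/n'$. Applying the bounded differences inequality to both, we obtain, with probability at least $1-\delta/(2d)$,
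\[
\sup_{\mathcal G}|\hat L-L|\le C\Lambda\Big\{\frac{J+r\log(d/\delta)}{n'}\Big\}^{1/2}\le\epsilon .
\]
Assume this at every node. Propositions \ref{prop:signal} and \ref{prop:approx} then give $L^*-\epsilon\le\hat L(\hat g)\le L^*+3\epsilon$.

Suppose $j\notin N$. By \eqref{eq:book}, $\hat\ell_{-j}\le Q^3\sigma\le Q^4\hat\ell$. Also $g^\circ\in\mathcal G_{-j}$, so $\hat L(\hat g_{-j})\le L^*+3\epsilon$ and $T_j\le4\epsilon$. The test does not reject.

Suppose $\kappa_{ij}\ge\kappa$. If $\hat\ell_{-j}>Q^4\hat\ell$, the test rejects. Otherwise Proposition \ref{prop:signal} gives $\hat L(\hat g_{-j})\ge L^*+9\epsilon$, so $T_j\ge6\epsilon$ and the test again rejects.

It remains to count operations. After $k$ Frank--Wolfe iterations the optimization error is at most $2C_f/(k+2)$, where $C_f$ is the curvature constant \citep[Theorem 1]{J13}. Here $C_f\le4\Lambda^2$, because the logistic loss has second derivative at most $1/4$ and its argument lies in $[-2\Lambda,2\Lambda]$. So $8\Lambda^2/\epsilon$ iterations suffice. Each iteration minimizes a linear function over the class. A minimizer uses a single block with values $\pm\Lambda$, and it is found in $d^{r-1}n^C$ operations. Consequently $\hat g$ involves at most $8r\Lambda^2/\epsilon\le n$ variables, and only these need a refit. Steps 1 and 2 also cost $d^{r-1}n^C$, since $\hat\ell_{-j}=\hat\ell$ unless $j$ lies in the minimizing set. Summing over the nodes completes the proof.
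\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
For a convex function $U$ on $\R$ and an interval $I=[a,a']$, let $\mu_U(I)=U'_+(a')-U'_-(a)$ be the increase in slope. We set $\mu_U(I)=\infty$ unless $U$ is finite near $I$. Put $\gamma=\kappa/16$ and $\theta=\kappa^2/8$. We show that each strong edge often carries a definite share of the curvature at node $i$, and that few edges can do so at once.

Fix $j$ and condition on $\bz^{(-i,-j)}$. The pair $(x,y)=(z^{(i)},z^{(j)})$ has density proportional to $\exp\{-U(x)-V_{ij}(x,y)-\tilde U(y)\}$, where $U$ and $\tilde U$ collect the other potentials at $i$ and at $j$. The density of $x$ is $q\propto e^{-U}Z$, where $Z(x)=\int e^{-V_{ij}(x,y)-\tilde U(y)}dy$ is log-concave. Let $F$ be the distribution function of $q$, let $\bar q=\sup q$, and put
\[
I_j=[F^{-1}(\gamma),F^{-1}(1-\gamma)],\qquad I_j'=[F^{-1}(2\gamma),F^{-1}(1-2\gamma)] .
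\]
The function $q\circ F^{-1}$ is concave on $(0,1)$, because its derivative is $(\log q)'\circ F^{-1}$. It follows that $q\ge\gamma\bar q$ and $|(\log q)'_\pm|\le\bar q/\gamma$ on $I_j$, and that $q\ge2\gamma\bar q$ on $I_j'$. Hence $|I_j|\le1/(\gamma\bar q)$, and $I_j'$ is at distance at least $\gamma/\bar q\ge\gamma^2|I_j|$ from both ends of $I_j$. Since $-\log Z$ is convex,
\begin{equation}\label{eq:others}
\mu_U(I_j)\,|I_j|\le\mu_{-\log q}(I_j)\,|I_j|\le2/\gamma^2 .
\end{equation}

Let $\Gamma=\{y:\mu_{V_{ij}(\cdot,y)}(I_j)|I_j|\le\theta\}$, and let $\mathcal E_j$ be the event $\{x\in I_j',\ y\notin\Gamma\}$. Take $x_1,x_2\in I_j'$ with midpoint $\bar x$. For $y\in\Gamma$ we have $V_{ij}(x_1,y)+V_{ij}(x_2,y)\le2V_{ij}(\bar x,y)+\theta$. Also $Z(x_1)Z(x_2)\le Z(\bar x)^2$. Therefore
\[
\{p(y\mid x_1)\,p(y\mid x_2)\}^{1/2}\ge e^{-\theta/2}\,p(y\mid\bar x),\qquad y\in\Gamma .
\]
The inequality $\TV^2\le2(1-\int\sqrt{p_1p_2})$ then gives
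\[
\TV^2\{p(\cdot\mid x_1),p(\cdot\mid x_2)\}\le\theta+2\,\PP(y\notin\Gamma\mid x=\bar x).
\]
Now draw $x_1,x_2$ independently from $q$. Both lie in $I_j'$ except with probability at most $8\gamma$. Their midpoint has density at most $2\bar q$, which is at most $q/\gamma$ on $I_j'$. By convexity of total variation, and after averaging over $\bz^{(-i,-j)}$,
\[
\kappa_{ij}\le\E\,\TV\{p(\cdot\mid x_1),p(\cdot\mid x_2)\}\le8\gamma+\{\theta+2\PP(\mathcal E_j)/\gamma\}^{1/2}.
\]
So $\kappa_{ij}\ge\kappa$ implies $\PP(\mathcal E_j)\ge\kappa^3/256$.

Suppose that $M\ge3$ of the events $\mathcal E_k$ occur at a point $\bz$, and write $\mu_k=\mu_{V_{ik}(\cdot,z^{(k)})}$. The corresponding intervals $I_k$ all contain $z^{(i)}$. Among them, let $I_{j_1}$ reach furthest left and $I_{j_2}$ furthest right. Each of the $M$ intervals lies in $I_{j_1}\cup I_{j_2}$. Because $z^{(i)}\in I_k'$, both $|I_{j_1}|$ and $|I_{j_2}|$ are at least $\gamma^2|I_k|$. Thus, for each of the remaining indices $k$,
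\[
\theta<\mu_k(I_k)|I_k|\le\gamma^{-2}\{\mu_k(I_{j_1})|I_{j_1}|+\mu_k(I_{j_2})|I_{j_2}|\}.
\]
Sum over these $k$ and apply \eqref{eq:others} with $j=j_1$ and $j=j_2$. This gives $(M-2)\theta\le4/\gamma^4$. Hence $\sum_j\PP(\mathcal E_j)\le C\kappa^{-6}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pair}]
By Theorem \ref{thm:degree} the degree is at most $C\kappa^{-9}$. Apply Theorem \ref{thm:main} and Remark \ref{rem} with $r=2$ and $m=\lceil C\kappa^{-9}\rceil+1$.
\end{proof}

The following lemma is an instance of the intersection property for connected supports; see \cite{P15}.

\begin{lemma}\label{lem:markov}
If $\bz$ is log-concave and $N=\{j:\kappa_{ij}>0\}$, then $p(x\mid\bff)$ depends only on $\bff_N$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the interior of the support of $\bff$. The density of $\bff$ is positive and continuous on $\Omega$. For $\bff\in\Omega$, the joint density is continuous at $(x,\bff)$ for all but at most two values of $x$. By Scheff\'e's lemma, $\bff\mapsto p(\cdot\mid\bff)$ is continuous from $\Omega$ to $L^1$. For $j\notin N$ it agrees almost everywhere with a function of $\bff_{-j}$, so it is constant on segments in direction $j$. A section of $\Omega$ with $\bff_N$ fixed is open and convex, so any two of its points are joined by a chain of such segments.
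\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimax}]
We first note that $\kappa(i,S'\mid S)$, and likewise $\kappa_{ij}$, changes by at most $4\eta$ when the law changes by $\eta$ in total variation. Indeed, $P_{S,S'}$ changes by at most $\eta$, and $P_{i\mid S}$ changes by at most $2\eta$ on average.

\emph{Upper bound.} The logarithm of the number of sets of size at most $2s+1$ is at most $Cs\log(d/s)$. Since $\kappa\le1/s$, the stated sample size is at least $Cs^3\log(d/s)$. By Lemma \ref{lem:white}, all the standardizations succeed with probability at least $7/8$.

Let $g$ be the density of a standardized set of size $k$. By Lemma \ref{lem:geom}(c), averaging $g$ over the grid intervals in one coordinate changes it by at most $CkQ_1^{-2}$ in $L^1$. These averaging operators are contractions, so averaging over cells changes $g$ by at most $Ck^2Q_1^{-2}$. The mass outside the box is at most $8kQ_1^{-2}$. By bounded differences, with probability at least $7/8$ the cell frequencies of every set have $\ell_1$ error at most
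\[
C\big[\{(2Q_1^3)^{2s+1}+s\log(d/s)\}/n\big]^{1/2}.
\]
At the stated sample size, every histogram is therefore within $\kappa/20$ of its target in total variation. Every $\hat\kappa(i,S'\mid S)$ is then within $\kappa/5$ of its target.

By Lemma \ref{lem:markov}, the set $S=N_i$ passes all the checks. Suppose that $S$ misses some $j\in N_i$, and take $S'=N_i\setminus S$. The triangle inequality and convexity of total variation give
\[
\kappa\le\kappa_{ij}\le2\,\E\,\TV\{p(\cdot\mid\bff),p(\cdot\mid\bff_S)\}=2\,\kappa(i,S'\mid S).
\]
So $S$ fails, and the smallest set that passes is $N_i$.

\emph{First lower bound.} Let $\phi$ be the standard normal density on $\R^d$, and let $a=C\kappa$. For $|S|=s+1$ define
\[
p_S(\bz)\propto\phi(\bz)\Big\{1+a\cos\Big(\sum_{l\in S}z^{(l)}\Big)\Big\}.
\]
The logarithm of the second factor has Hessian of norm at most $Ca(s+1)\le1$, so $p_S$ is log-concave. Fix $j,l\in S$. Let $\alpha$ be the sum of the other coordinates in $S$, and put $\xi_j=e^{\mathrm iz^{(j)}}-e^{-1/2}$. Relative to the standard normal law, the conditional density of the pair differs from the product of its marginals by $a\,\mathrm{Re}(e^{\mathrm i\alpha}\xi_j\xi_l)+O(a^2)$, uniformly. The normal expectation of $|\mathrm{Re}(e^{\mathrm i\alpha}\xi_j\xi_l)|$ is a positive, continuous and periodic function of $\alpha$. So $\kappa_{jl}\ge ca\ge\kappa$.

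Thus $p_S\in\mathcal P(d,s,\kappa)$, and its graph is the clique on $S$. Also $\mathrm{KL}(p_S,\phi)\le Ca^2$. Fano's inequality over the $\binom d{s+1}$ choices of $S$ gives $n^*\ge cs\kappa^{-2}\log(d/s)$.

\emph{Second lower bound.} We may assume that $s^6\kappa$ is below a small absolute constant, since otherwise the first bound dominates. We use random signs shared by two conditional laws, as in \cite{RTLV09}. Put $k=s-1$. Take nodes $x,y,f_1,\dots,f_k$, and let all other nodes be independent standard normal. Set $u=x-\sum_lf_l$ and $v=y-\sum_lf_l$. If $(u,v,\bff)$ has the standard normal density $\phi$, then every pair of these nodes except $\{x,y\}$ has absolute partial correlation $1/\sqrt3$ or $2/3$.

Let $a=C\sqrt\kappa$ and $h^2=Cak^3$, so that $h\le1$. Choose a smooth $\chi:[0,1]\to[0,1]$ that vanishes near the endpoints, equals one on $[1/(4k),1-1/(4k)]$, and has $|\chi'|\le Ck$ and $|\chi''|\le Ck^2$. Extend it periodically and put $\psi(\bff)=\prod_l\chi(f_l/h)$. The fractional part of $f_l/h$ has density at most $1.4$, so $\E\psi^2\ge(1-0.7/k)^k\ge0.3$. Let $\omega(\bff)$ be a sign that is constant on each cube of the grid of side $h$. Define
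\begin{align*}
p_\omega&=\phi\cdot(1+a\omega\psi\sin u)(1+a\omega\psi\sin v),\\
\bar p&=\phi\cdot(1+a^2\psi^2\sin u\sin v).
\end{align*}
The logarithm of each perturbing factor has Hessian of norm at most $Cak^3/h^2$ in $(u,v,\bff)$. This is at most $1/2$ if the constant in $h$ is large enough, so all these densities are log-concave. They are within $Ca$ of $\phi$ in total variation, so the edges of the Gaussian model keep strength at least $\kappa$. Under $p_\omega$ the edge $\{x,y\}$ is absent. Under $\bar p$ its strength is $\frac12a^2\,\E\psi^2\,(\E|\sin u|)^2\ge\kappa$. Hence all the laws lie in $\mathcal P(d,s,\kappa)$.

Draw the signs independently and uniformly. The law of $\bff$ is the same in every model. Given that the $n$ values of $\bff$ fall in distinct cubes, the mixture of the $p_\omega^{\otimes n}$ coincides with $\bar p^{\otimes n}$. The total variation distance between the two is therefore at most the collision probability, which is at most $n^2h^k/2$. Recovery with probability $3/4$ requires this distance to be at least $1/2$. So $n^*\ge h^{-k/2}\ge\{c/(s^6\kappa)\}^{(s-1)/8}$. Averaging the two lower bounds completes the proof.
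\end{proof}

\end{document}
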